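\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\title{$\mathcal C^0$-rigidity of the Gauss map of Legendrian submanifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a contact homeomorphism takes a Legendrian submanifold to another one, the difference between their Gauss maps is pulled back from the Gauss map of a closed exact Lagrangian in a cotangent bundle. This proves a conjecture of Asano, Ike, Kuo and Li for Legendrian spheres, and on homotopy groups in general. We also show that contact homeomorphisms detect some exotic spheres.
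\end{abstract}

\section*{Introduction}

A diffeomorphism which is a $\mathcal C^0$-limit of contactomorphisms is contact \cite{MS}. One therefore calls a homeomorphism $\phi:Y\to Y'$ between contact manifolds \emph{contact} if it is the limit, uniformly on compact sets, of contact embeddings $\phi_k$ whose domains exhaust $Y$. What does such a map remember of a Legendrian submanifold $\Lambda$? Dimitroglou Rizell and Sullivan showed that $\Lambda'=\phi(\Lambda)$ is Legendrian as soon as it is smooth, when $\Lambda$ is properly embedded and the $\phi_k$ are supported in a fixed compact set \cite{DRS2}. For knots in dimension three, $\Lambda'$ is even contactomorphic to $\Lambda$ \cite{DRS1}. In higher dimension, they point out that much weaker relations between $\Lambda$ and $\Lambda'$ are unknown.

We study the most classical one. Extend $T\Lambda'$ to a Lagrangian subbundle of the contact structure near $\Lambda'$. Comparing $d\phi_k(T\Lambda)$ with this subbundle gives, on any compact part of $\Lambda$ and for large $k$, a homotopy class of maps $g_k$ to the stable Lagrangian Grassmannian $U/O$. When $Y=Y'$ is polarized and the $\phi_k$ are contact isotopic to the identity, $g_k$ is the difference between the Gauss maps of $\Lambda$ and $\Lambda'$. Asano, Ike, Kuo and Li conjectured that this difference is trivial \cite[\S1.2]{AIKL}. They proved that, in cosphere bundles, it becomes trivial after composition with the delooped $J$-homomorphism $J:U/O\to B(\Z\times BG)$. This accounts for the Maslov class, but leaves infinitely many possibilities on a sphere of dimension $5,9,13,\dots$

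Call \emph{nearby Lagrangian} a closed exact Lagrangian submanifold $L$ of the cotangent bundle of a closed manifold, and write $g_L:L\to U/O$ for its stable Gauss map.

\begin{thm}\label{gauss}
Let $\phi$ be a contact homeomorphism between arbitrary contact manifolds, which takes a Legendrian submanifold $\Lambda$ onto a Legendrian submanifold $\Lambda'$. Let $K\subset\Lambda$ be a compact smooth domain. For every large $k$, there are a nearby Lagrangian $L$ and a map $v:K\to L$ such that $g_k|_K\simeq g_L\circ v$. Consequently:
\begin{enumerate}
\item $g_k|_K$ vanishes on all homotopy groups, and $J\circ g_k|_K$ is null-homotopic;
\item $g_k$ is null-homotopic if $\Lambda$ is a homotopy sphere, or is closed of dimension at most $4$.
\end{enumerate}
\end{thm}

The consequences rest on a theorem of Abouzaid, Courte, Guillermou and Kragh: \emph{for every nearby Lagrangian, $g_L$ vanishes on all homotopy groups and $J\circ g_L$ is null-homotopic} \cite{ACGK} (the second fact was first obtained by Jin). It is observed in \cite{AIKL} that such Lagrangian results do not apply directly, because $\phi_k(\Lambda)$ may have short Reeb chords. Theorem \ref{gauss} removes this obstacle. It does not prove the conjecture for every $\Lambda$. In the remaining cases it reduces the conjecture, on compact sets, to the triviality of $g_L$. To our knowledge that question is open (see \cite{CS}); the nearby Lagrangian conjecture, which predicted a positive answer, has recently been disproved \cite{OAI}.

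The proof has a parallel in Opshtein's work on characteristic foliations \cite{Op}. He encodes a smooth structure by local deformations, his \emph{hammers}, through conditions which only involve the positions of points and so survive a $\mathcal C^0$-limit. Being local, a hammer can be moved to the round sphere, where a global theorem (non-squeezing) applies. Contact hammers were used in dimension three in \cite{SS}. Here the deformation, which we call a \emph{press}, flattens a neighbourhood of a Legendrian onto it. For Legendrians which are not closed, we follow Opshtein and move it to the round sphere as well. The global theorem is the one of \cite{ACGK}.

For closed Legendrians, presses also give access to the smooth structure.

\begin{thm}\label{smooth}
If a contact homeomorphism $\phi$ takes a closed connected Legendrian $\Lambda$ onto a Legendrian $\Lambda'$, then $T^*(\Lambda\times S^1)$ and $T^*(\Lambda'\times S^1)$ are exact symplectomorphic, and the normal invariant of $\phi:\Lambda\to\Lambda'$ is $2$-torsion. In particular, a Legendrian exotic $10$-sphere of order $3$ in $\Theta_{10}$ is never taken onto a Legendrian standard sphere.
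\end{thm}

Section \ref{presses} introduces presses, and deduces the closed case of theorem \ref{gauss} from a comparison between two presses. This comparison is established in section \ref{comparison}. Section \ref{local} treats Legendrians which are not closed, and ends with the proof of theorem \ref{smooth}.

\section{Contact presses.}\label{presses}

Contact structures are cooriented, and contact maps preserve coorientations. By degree theory, the inverses $\phi_k^{-1}$ are eventually defined on each compact subset of $Y'$ and converge there to $\phi^{-1}$; also, $\phi$ restricts to a contact homeomorphism on any open set (the argument of \cite[Introduction]{BO} applies unchanged).

Two Lagrangian subbundles $\ell,\ell'$ of a symplectic vector bundle over a compact base $B$ have a stable difference $d(\ell,\ell')\in[B,U/O]$, see \cite[\S2.1]{ACGK}. It is invariant under homotopies, additive under direct sums, and zero when $\ell$ and $\ell'$ are equal or transverse. The map $g_L$ is the difference between $TL$ and the cotangent fibres. On $J^1\Lambda$ we use the coordinates $(q,p,z)$, the form $dz-p\,dq$, and the dilations
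$$
\delta_t(q,p,z)=(q,e^{-t}p,e^{-t}z).
$$
We call \emph{vertical} the Lagrangian subbundle of the contact structure spanned by the $p$-directions.

\begin{definition}
Let $\Lambda$ be a closed Legendrian in a contact manifold $V$. A press on $\Lambda$ is a contactomorphism, equal to the identity on $\Lambda$, from an open neighbourhood $O$ of $\Lambda$ onto a subset of $J^1\Lambda$ which is mapped into itself by $\delta_t$ for all $t\geq0$. We still write $\delta_t:O\to O$ for the induced maps. The trace of a compact set $C\subset O$ is
$$
\tr(C):=\Lambda\cup\bigcup_{t\geq0}\delta_t(C).
$$
\end{definition}

The trace is the union of $\Lambda$ and of the image of $[0,1]\times C$ under $(c,q,p,z)\mapsto(q,cp,cz)$. Hence it is a compact subset of $O$, and:
\begin{equation}\label{usc}
\begin{array}{c}
\text{every neighbourhood of $\tr(C)$ contains the trace}\\
\text{of some compact neighbourhood of $C$.}
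\end{array}
\end{equation}
Primes will always refer to a second press.

\begin{definition}\label{definter}
Two presses on $\Lambda,\Lambda'\subset V$ are interlaced if
$$
\Lambda'\subset O,\qquad \tr(\Lambda')\subset O',\qquad \tr'\big(\tr(\Lambda')\big)\subset O.
$$
Then $\Lambda\subset O'\subset J^1\Lambda'$. We denote by $\varpi:\Lambda\to\Lambda'$ the projection, and by $g(\Lambda,\Lambda')$ the difference between $T\Lambda$ and the vertical subbundle of $J^1\Lambda'$.
\end{definition}

Interlacing involves no derivative, and this is why it survives $\mathcal C^0$-approximation. The next statement refines the mutual squeezing of neighbourhoods observed in \cite{DRS2}.

\begin{prop}\label{existence}
In the situation of theorem \ref{gauss}, assume that $\Lambda$ is closed. For large $k$, the Legendrians $\phi_k(\Lambda)$ and $\Lambda'$ carry interlaced presses. If $\phi_k(\Lambda)$ is parametrized by $\phi_k$, then $g(\phi_k(\Lambda),\Lambda')=g_k$ and $\varpi\simeq\phi|_\Lambda$.
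\end{prop}

\begin{proof}
By the Legendrian neighbourhood theorem, $\Lambda$ has a press with relatively compact domain $O_0$, and $\Lambda'$ has a press whose domain $O'$ is relatively compact in $\phi(O_0)$. Transport the first one by $\phi_k$. For large $k$, its domain $O=\phi_k(O_0)$ contains $O'$. The sets $\phi_k^{-1}(\Lambda')$ eventually lie in any neighbourhood of $\Lambda$. By \eqref{usc}, so do their traces. The images of these traces by $\phi_k$ thus end up in $O'$. The three inclusions of definition \ref{definter} follow.

Along $\Lambda'$, the vertical subbundle is transverse to $T\Lambda'$, hence homotopic to it. This gives the equality with $g_k$. Finally, $\varpi\circ\phi_k$ converges uniformly to $\phi$ on $\Lambda$.
\end{proof}

Our main point is that two interlaced presses, however tangled, produce an embedded Lagrangian.

\begin{prop}\label{key}
If two closed Legendrians $\Lambda,\Lambda'$ carry interlaced presses, there is an exact symplectomorphism
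$$
\Phi:T^*(\Lambda\times S^1)\longrightarrow T^*(\Lambda'\times S^1)
$$
with the following property. Let $L$ be the image of the zero section, and let $v:\Lambda\to L$ be the restriction of $\Phi$ to $\Lambda\times\{0\}$. Then $g_L\circ v\simeq g(\Lambda,\Lambda')$, and the projection of $v$ to $\Lambda'\times S^1$ is homotopic to $(\varpi,0)$.
\end{prop}

\begin{proof}[Proof of theorem \ref{gauss} for closed $\Lambda$ (assuming proposition \ref{key})]
Propositions \ref{existence} and \ref{key} give a nearby Lagrangian $L$ with $g_k\simeq g_L\circ v$. Point 1 is then the theorem of \cite{ACGK} quoted above, and it implies point 2 for homotopy spheres. The map $J$ is an isomorphism on $\pi_i$ for $i\leq3$, and $\pi_4(U/O)=0$. So a map from a complex of dimension at most $4$ to $U/O$ is null-homotopic as soon as its composition with $J$ is.
\end{proof}

\section{Proof of proposition \ref{key}}\label{comparison}

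The argument goes as follows. A map which contracts a contact form has a mapping torus which is a Liouville manifold, and the mapping torus of a press on $\Lambda$ is $T^*(\Lambda\times S^1)$. Two interlaced presses can be applied one after the other. This joins them by a path of contractions, along which Moser's argument identifies the mapping tori. The mapping torus construction is due to Huang \cite{Huang}. We give the details because we need it with a parameter.

Fix a contact form $\alpha$ on $V$ and a relatively compact open set $M\subset V$. A \emph{contraction} is a contact embedding $f$, defined near $\overline M$, such that
$$
f(\overline M)\subset M,\qquad f^*\alpha=e^{-h}\alpha\quad\text{with }h>0\text{ on }\overline M.
$$
Its lift $F(s,x):=(s+h(x),f(x))$ is an open embedding of $\R\times M$ into itself which preserves $e^s\alpha$. Let $Q(f)$ be the quotient of $\R\times M$ by the equivalence relation generated by $(s,x)\sim F(s,x)$.

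\begin{lemma}\label{liouville}
Let $(f_\tau)_{\tau\in[0,1]}$ be a smooth path of contractions. The spaces $Q(f_\tau)$, with the forms induced by $e^s\alpha$, are the completions of a smooth family of Liouville domains. Hence there is a smooth family of exact symplectomorphisms $\Phi_\tau:Q(f_\tau)\to Q(f_0)$ with $\Phi_0=\mathrm{Id}$.
\end{lemma}

\begin{proof}
We work on $\R\times M\times[0,1]$ and omit $\tau$ from the notation. Choose $c>0$ with $h\geq c$. Since $F$ is injective, the equivalence relation is the union of the graphs of the iterates $F^j$, $j\geq 0$, and of their transposes. As $F^j$ raises $s$ by at least $jc$, this union is locally finite, hence closed. The quotient map is open, and it is injective on slabs of height less than $c$. So the quotient is a Hausdorff manifold, locally diffeomorphic to $\R\times M\times[0,1]$. The form $e^s\alpha$ and its Liouville field $\partial_s$ descend to it, and the flow of $\partial_s$ is complete.

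Put $A:=\bigcap_jf^j(M)=\bigcap_jf^j(\overline M)$. The compact set $f(\overline M)\setminus f^2(M)$ is contained in the open set $M\setminus f^3(\overline M)$. Choose a smooth function $\chi\geq0$ of $(x,\tau)$, positive on the former and compactly supported in the latter. On the quotient, define
$$
\rho([s,x]):=\sum_{(s',x')\sim(s,x)}e^{s'}\chi(x').
$$
In this sum, the term coming from $F^j(s,x)$ vanishes for $j\geq3$. The term coming from $F^{-j}(s,x)$, extended by zero, is smooth, is supported in $\R\times f^j(M)$, and is at most $e^{s-jc}\max\chi$. Therefore $\rho$ is continuous. It vanishes when $x\in A$. When $x\notin A$ the sum is locally finite, and one of its points $x'$ lies in $f(M)\setminus f^2(M)$; so $\rho$ is smooth and positive there. Moreover $\partial_s\rho=\rho$.

We claim that $W:=\{\rho\leq1\}$ is compact. Each class has representatives $(s,x)$ with $s\geq0$ and $x\in f(\overline M)$. Take one for which $s$ is minimal. If $x\in f^2(M)$, then $F^{-1}(s,x)$ lies over $f(\overline M)$, so minimality gives $s\leq\max h$. Otherwise $x\in f(\overline M)\setminus f^2(M)$, and $\rho\geq e^s\chi(x)$ bounds $s$ from above on $W$. Thus $W$ is a closed subset of the image of a compact set.

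The field $\partial_s$ is tangent to the levels of $\tau$ and points out of $W$ along $\{\rho=1\}$. So $W$ is a smooth family of Liouville domains over $[0,1]$. The flow of $\partial_s$ identifies $\{\rho\geq1\}$ with $[0,\infty)\times\{\rho=1\}$, so the $Q(f_\tau)$ are their completions. The last assertion is Moser's theorem for the completions of a homotopy of Liouville domains \cite[Proposition 11.8]{CE}.
\end{proof}

Consider now a press on $\Lambda$, and assume that $\Lambda\subset M$ and $\overline M\subset O$. On $\R\times O$, define the coordinate $\sigma$ by $e^s\alpha=e^\sigma(dz-p\,dq)$.

\begin{lemma}\label{model}
If $\delta_N$ is a contraction of $M$, then $Q(\delta_N)$ is exact symplectomorphic to $T^*(\Lambda\times\R/N\Z)$. The projection to the base is $(q,\sigma)$, and the zero section is the image of $\R\times\Lambda$.
\end{lemma}

\begin{proof}
Send $(\sigma,q,p,z)$ to the covector $-e^\sigma(p\,dq+z\,d\sigma)$ at the point $(q,\sigma)$. This is a diffeomorphism $\R\times J^1\Lambda\to T^*(\Lambda\times\R)$, which pulls the canonical form back to
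$$
e^\sigma(dz-p\,dq)-d(e^\sigma z).
$$
It conjugates the lift $F(\sigma,q,p,z)=(\sigma+N,q,e^{-N}p,e^{-N}z)$ to the translation by $N$ in the base, and the function $e^\sigma z$ is $F$-invariant. Every orbit of $F$ in $\R\times J^1\Lambda$ meets $\R\times M$, because $M$ is a neighbourhood of $\Lambda$, and it stays there afterwards. So $Q(\delta_N)$ is the whole quotient of $\R\times J^1\Lambda$ by $F$.
\end{proof}

\begin{lemma}\label{path}
Given two interlaced presses, there is an open set $M\supset\Lambda\cup\Lambda'$, relatively compact in $O\cap O'$, such that for large $N$ the maps $\delta'_N$ and $\delta_N$ are joined by a smooth path of contractions of $M$.
\end{lemma}

\begin{proof}
The set $\tr(\Lambda')$ is its own trace. Applying \eqref{usc} to both presses, we find a compact neighbourhood $C_0\subset O$ of it such that
$$
C:=\tr(C_0)\subset O',\qquad C':=\tr'(C)\subset O.
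$$
Let $M:=\bigcup_{t\geq0}\delta_t(\operatorname{Int}C_0)$. This open set contains $\Lambda\cup\Lambda'$, is mapped into itself by all the $\delta_t$, and satisfies $\overline M\subset C$. Consider the two consecutive paths
$$
\delta_t\circ\delta'_N\quad(t\text{ from }0\text{ to }N),\qquad
\delta_N\circ\delta'_t\quad(t\text{ from }N\text{ to }0).
$$
They are defined near $\overline M$. For large $N$ we have $\delta'_N(C)\subset M$ and $\delta_N(C')\subset M$, so all these maps send $\overline M$ into $M$.

On the compact sets $C'\subset O'$ and $\tr(C')\subset O$, the ratio between $\alpha$ and the standard form of the corresponding jet space is bounded above and below. Hence there is a constant $b$, independent of $t\geq0$, such that $\delta'_t$ multiplies $\alpha$ by at most $be^{-t}$ on $C$, and $\delta_t$ does so on $C'$. Along both paths, the conformal factor is thus at most $b^2e^{-N}$, which is less than $1$ for large $N$. It remains to concatenate the paths, after making them stationary near their ends.
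\end{proof}

We can now conclude. Let $f_\tau$ be the path of lemma \ref{path}, with $f_0=\delta'_N$ and $f_1=\delta_N$. By lemma \ref{model}, and after rescaling the circle,
$$
Q(f_0)=T^*(\Lambda'\times S^1),\qquad Q(f_1)=T^*(\Lambda\times S^1).
$$
Let $\Phi:=\Phi_1$ be given by lemma \ref{liouville}. To compute the Gauss map, consider for each $\tau$ the map $i_\tau:\Lambda\to Q(f_\tau)$, $x\mapsto[0,x]$, and the Lagrangian subbundle $\ell_\tau$ of $i_\tau^*TQ(f_\tau)$ tangent to the image of $\R\times\Lambda$. The pairs $(\Phi_\tau\circ i_\tau,\ d\Phi_\tau(\ell_\tau))$ form a homotopy of families of Lagrangian planes in $T^*(\Lambda'\times S^1)$. So their difference with the cotangent fibres does not depend on $\tau$.

For $\tau=1$, the image of $\R\times\Lambda$ is the zero section, in which $i_1$ is homotopic to the inclusion of $\Lambda\times\{0\}$. The difference is therefore $g_L\circ v$.

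For $\tau=0$, use the coordinates of the second press, and split the tangent bundle of $\R\times O'$ symplectically as $\langle\partial_\sigma,\partial_z\rangle\oplus\xi$, where $\xi$ is the contact structure. Then $\ell_0=\R\partial_\sigma\oplus T\Lambda$. The cotangent fibres are the levels of $(q,\sigma)$, so their tangent bundle is the sum of $\R\partial_z$ and of the vertical subbundle. The difference is therefore $g(\Lambda,\Lambda')$.

Finally, $v\simeq i_0$, and $i_0$ projects to $(\varpi,\sigma)$, where $\sigma$ is a real-valued function on $\Lambda$. This map is homotopic to $(\varpi,0)$. \hfill$\square$

\section{Open Legendrians and smooth structures.}\label{local}

\subsection{A local version of the argument.}

When $\Lambda$ is not closed, we move each germ of $\phi$ along $\Lambda$ to the round sphere. There a Legendrian disc closes up into a Legendrian sphere, and the region where we control nothing is a ball, which a press can absorb. Comparing nested balls in this way is an idea familiar from Kister's theorem on microbundles \cite{Kister}. Since the germs come in a family, we first need a fibred form of our definitions.

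Let $X$ be a closed manifold and $P\to X$ a bundle whose fibres are contact manifolds. Let $S\subset P$ be a compact subbundle with Legendrian fibres. A \emph{fibred press} on $S$ is defined as before, using a fibrewise contactomorphism onto an open subset of the bundle $J^1(S/X)$ of jet spaces of the fibres. Traces, interlacing and the class $g(S,S')\in[S,U/O]$ are defined fibrewise.

\begin{lemma}\label{fibred}
If $S,S'\subset P$ carry interlaced fibred presses, they embed as Legendrians in some contact manifold, where they carry interlaced presses with the same class $g(S,S')$.
\end{lemma}

\begin{proof}
Let $V$ be the set of tangent hyperplanes of $P$ which cut the fibres along their contact planes, with its tautological hyperplane field $\tilde\xi$. Locally, let $\alpha_x$ be a contact form on the fibre over $x\in X$. The points of $V$ are the kernels of the forms $\alpha_x-\eta\,dx$, and $\tilde\xi=\ker(\alpha_x-\eta\,dx)$ is a contact structure. This construction is natural under fibrewise contactomorphisms of open sets. It turns $J^1(S/X)$ into $J^1S$, and dilations into dilations. So a fibred press lifts to a press whose domain is the full preimage of $O$. Its Legendrian $\tilde S$ consists of the hyperplanes containing $TS$, and projects diffeomorphically to $S$. The projection $V\to P$ maps traces to traces, so the lifted presses are interlaced.

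The $\eta$-directions span an isotropic subbundle $I\subset\tilde\xi$, whose reduction is the fibrewise contact structure $\xi$. Choose a symplectic splitting $\tilde\xi=\xi\oplus I\oplus I^*$. The vertical subbundle of $J^1S'$ is $\ell\oplus I$, where $\ell$ is the vertical subbundle of $J^1(S'/X)$. The bundle $T\tilde S$ meets $I$ trivially, and its reduction is the fibrewise tangent bundle $T(S/X)$. As $t\to\infty$, the symplectic maps $\mathrm{Id}\oplus e^{-t}\oplus e^{t}$ deform $T\tilde S$ to $T(S/X)\oplus I^*$, and they preserve $\ell\oplus I$. Hence $d(T\tilde S,\ell\oplus I)=d(T(S/X),\ell)$.
\end{proof}

We now describe the model. On the unit sphere $S^{2n+1}\subset\C\times\C^n$, write $w=(w_0,w')$ and $\infty:=(1,0)$. The Cayley transform
$$
\zeta=\frac{w'}{1-w_0},\qquad |\zeta|^2+i\kappa=\frac{1+w_0}{1-w_0}
$$
identifies $S^{2n+1}\setminus\{\infty\}$ with the Heisenberg group $\C^n\times\R$, whose contact structure is $\ker\big(d\kappa-2\im(\bar\zeta\cdot d\zeta)\big)$. The real sphere $S:=S^{2n+1}\cap\R^{n+1}$ is Legendrian, and corresponds to $\R^n\times\{0\}$. The maps $D_c(\zeta,\kappa):=(c\zeta,c^2\kappa)$, $c>0$, extend to contactomorphisms of the sphere which preserve $S$ and commute with $U(n)$. They multiply by $c$ the gauge
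$$
\|w\|:=(|\zeta|^4+\kappa^2)^{1/4}=\left|\frac{1+w_0}{1-w_0}\right|^{1/2}\in[0,\infty].
$$
Put $B(r):=\{\|w\|<r\}$ and $Z(r):=S\cup\{\|w\|\geq r\}$. The set $Z(r)$ is compact, with complement $B(r)\setminus S$.

\begin{lemma}\label{sphere}
For every $\eps>0$, there is an $O(n)$-equivariant press on $S$ such that $Z(r)\subset O$ and $\tr(Z(r))\subset Z(r/2)$ for all $r\geq2\eps$.
\end{lemma}

\begin{proof}
Conjugating by $D_\eps$, we may assume that $\eps=1$. Write $w=x+iy$ with $x,y\in\R^{n+1}$, and let $O:=\{x\neq0\}$. Define $(q,p,z)\in J^1S$ by $q=x/|x|$ and $y/|x|=zq+p/2$, with $p\perp q$. Then $x\cdot dy-y\cdot dx=|x|^2(dz-p\cdot dq)$, so these coordinates define an equivariant press. It acts by
$$
\delta_t(w)=\frac{x+ie^{-t}y}{m},\qquad m:=|x+ie^{-t}y|\in[\,|x|,1].
$$
Suppose that $\|w\|\geq2$. Then $|1-w_0|\leq2/\|w\|^2\leq1/2$. Hence $x_0\geq1/2$, so $w\in O$ and $m\geq1/2$. Let $w_0^t$ be the first coordinate of $\delta_t(w)$. Its real part lies in $[x_0,1]$, and its imaginary part has modulus at most $2|y_0|$. So $|1-w_0^t|\leq2|1-w_0|$ and $|1+w_0^t|\geq1$. Therefore
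$$
\|\delta_t(w)\|^2\geq\frac1{2|1-w_0|}\geq\frac{\|w\|^2}4.\qedhere
$$
\end{proof}

A Euclidean vector bundle $E\to X$ of rank $n$ has an associated bundle $P(E)$ with fibre $S^{2n+1}$. By equivariance, $S$, $B(r)$, $Z(r)$ and the presses of lemma \ref{sphere} make sense in $P(E)$.

\begin{lemma}\label{extension}
Let $\psi$ be a fibrewise contact embedding of a neighbourhood of $\overline{B(r)}\subset P(E)$ into $P(E')\setminus\{\infty\}$. Then $\psi$ agrees on $\overline{B(r)}$ with a fibrewise contactomorphism $P(E)\to P(E')$.
\end{lemma}

\begin{proof}
We deform $\psi$ through fibrewise contact embeddings. Using Heisenberg translations, we first arrange that $\psi(0)=0$ in each fibre. Since $d\psi$ preserves the contact plane $\{d\kappa=0\}$ at the origin, Taylor's formula shows that $D_c^{-1}\circ\psi\circ D_c$, $c\in(0,1]$, extends smoothly to $c=0$. The limit has the form
$$
(\zeta,\kappa)\mapsto(A\zeta,\ \mu\kappa+\beta(\zeta)),
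$$
with $A$ real linear, $\mu>0$ and $\beta$ quadratic. It is contact, which forces $\beta=0$ and $A$ to be conformally symplectic with factor $\mu$. Polar decomposition then deforms $A$ to a unitary isomorphism $E\otimes\C\to E'\otimes\C$. This last map extends to $P(E)\to P(E')$. We conclude by the contact isotopy extension theorem, that is, by cutting off the fibrewise contact Hamiltonians of the deformation.
\end{proof}

\begin{proof}[Proof of theorem \ref{gauss} in general]
After shrinking $Y$ and $Y'$, we may assume that $\Lambda$ and $\Lambda'$ are closed subsets. Let $X$ be the double of $K$, and let $u:X\to K$ be a smooth map whose restriction to one half is homotopic to the identity. It is enough to realize $g_k\circ u$ as a pull-back from a nearby Lagrangian.

Choose metrics on $\Lambda$ and $\Lambda'$. The Legendrian neighbourhood theorem and the exponential map provide $r_0>0$ and contact charts $a_x:B(r_0)\to Y$, defined in the sphere associated with $T_x\Lambda$. They depend smoothly on $x\in K$, and satisfy $a_x(0)=x$ and $a_x^{-1}(\Lambda)=S\cap B(r_0)$. Choose similar charts $a'_{x'}$ for $x'\in\Lambda'$ near $\phi(K)$. By compactness, we can choose successively $r_1<r_0$, $r_2<r_0$ and $r_3<r_1$ such that
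\begin{align*}
\phi\big(a_x\overline{B(r_1)}\big)&\subset a'_{x'}B(r_0),\\
a'_{x'}\overline{B(r_2)}&\subset\phi\big(a_xB(r_1/2)\big),\\
\phi\big(a_x\overline{B(r_3)}\big)&\subset a'_{x'}B(r_2/2),
\end{align*}
for all $x\in K$ and $x'=\phi(x)$. These inclusions persist for $x'$ close to $\phi(x)$. Fix a smooth map $u':X\to\Lambda'$ so close to $\phi\circ u$ that they hold for all pairs $(u(\cdot),u'(\cdot))$.

Let $P:=P(u^*T\Lambda)$ and $P':=P(u'^*T\Lambda')$. Endow $S\subset P$ and $S'\subset P'$ with the presses of lemma \ref{sphere}, for $\eps=\frac14\min r_i$. For large $k$, the fibrewise map $a'^{-1}\circ\phi_k\circ a$ is defined near $\overline{B(r_1)}$. Lemma \ref{extension} extends it to $\Psi_k:P\to P'$. On $\overline{B(r_1)}$, the $\Psi_k$ converge to $\psi:=a'^{-1}\circ\phi\circ a$, and $\psi^{-1}(S')=S\cap\overline{B(r_1)}$. On $\overline{B'(r_2)}$, their inverses converge to $\psi^{-1}$.

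We claim that for large $k$, the press on $\Psi_k(S)$ transported by $\Psi_k$ is interlaced with the press on $S'$. We choose four compact sets $W_i$, independent of $k$. All the inclusions below involving $\Psi_k$ hold for large $k$.
\begin{enumerate}
\item The compact set $P\setminus O$ lies in $B(r_3)\setminus S$, so its image by $\psi$ misses $Z'(r_2/2)$. Hence $Z'(r_2/2)$ has a compact neighbourhood $W_3\subset O'$ with $W_3\subset\Psi_k(O)$.
\item By lemma \ref{sphere} and \eqref{usc}, $Z'(r_2)$ has a compact neighbourhood $W_2\subset O'$ with $\tr'(W_2)\subset W_3$.
\item The compact set $P'\setminus\operatorname{Int}W_2$ lies in $B'(r_2)\setminus S'$, so its image by $\psi^{-1}$ misses $Z(r_1/2)$. Hence $Z(r_1/2)$ has a compact neighbourhood $W_1\subset O$ with $\Psi_k(W_1)\subset W_2$.
\item As in step 2, $Z(r_1)$ has a compact neighbourhood $W_0\subset O$ with $\tr(W_0)\subset W_1$.
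\item The compact set $P\setminus\operatorname{Int}W_0$ lies in $B(r_1)\setminus S$, so its image by $\psi$ misses $S'$. Hence $S'\subset\Psi_k(W_0)$.
\end{enumerate}
Now read these steps backwards. We have $S'\subset\Psi_k(O)$. The trace of $S'$ under the transported press lies in $\Psi_k(W_1)\subset W_2\subset O'$. The trace of that set under the second press lies in $W_3\subset\Psi_k(O)$. The claim is proved.

By lemma \ref{fibred} and proposition \ref{key}, the class $g(\Psi_k(S),S')$ is pulled back from the Gauss map of a nearby Lagrangian in $T^*(S'\times S^1)$. Restrict this class to the section $X\to S$ given by the origins. Near this section, $\Psi_k$ is just $\phi_k$ read in the charts. The image of the section converges to $\psi(0)\subset S'$, and along $S'$ the vertical subbundle is transverse to $T(S'/X)$, which is $T\Lambda'$ read in the charts. So the restricted class is $g_k\circ u$. Point 1 follows from \cite{ACGK} as before.
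\end{proof}

\subsection{Proof of theorem \ref{smooth}.}

The symplectomorphism $\Phi$ is given by propositions \ref{existence} and \ref{key}. For the second assertion we use a theorem of Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK}: \emph{if $L\subset T^*B$ is a nearby Lagrangian, with $L$ and $B$ connected, then the projection $L\to B$, which is known to be a homotopy equivalence, has $2$-torsion normal invariant in $[B,G/O]$.}

Apply it to the image of the zero section by $\Phi$. We get a homotopy equivalence $f:\Lambda\times S^1\to\Lambda'\times S^1$ with $2$-torsion normal invariant, whose restriction to $\Lambda\times\{0\}$ is homotopic to $(\phi,0)$. The second component of $f$ defines a class in $H^1(\Lambda\times S^1;\Z)$. This class vanishes on $\Lambda\times\{0\}$, and it is primitive because $f$ is a homotopy equivalence. So it is $\pm[d\theta]$, where $\theta$ is the coordinate on the circle. After a homotopy, and possibly a reflection of the circle, $f$ is therefore a smooth map of the form
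$$
f(x,\theta)=(f_\theta(x),\theta),\qquad f_0\simeq\phi|_\Lambda.
$$
Such a map is transverse to $\Lambda'\times\{0\}$, with preimage $\Lambda\times\{0\}$. Hence the normal invariant of $f$ restricts on $\Lambda'\times\{0\}$ to that of $f_0$, which is thus $2$-torsion.

Finally, $\Theta_{10}\simeq\Z/6$, and the normal invariant embeds this group in $\pi_{10}(G/O)$, because $bP_{11}=0$ \cite{KM}. A sphere of order $3$ therefore has a normal invariant which is not $2$-torsion. \hfill$\square$

\medskip
The last assertion of theorem \ref{smooth} is not empty. A homotopy $10$-sphere $\Sigma$ is stably parallelizable, so $T\Sigma\otimes\C$ is trivial. By Gromov's $h$-principle and general position, $\Sigma$ embeds as a Legendrian in every contact manifold of dimension $21$.

Proposition \ref{key} also applies to any contactomorphism between $J^1\Lambda$ and $J^1\Lambda'$, since two presses defined on the whole of $V$ are always interlaced. The same proof then shows that $J^1\Sigma$ is not contactomorphic to $J^1S^{10}$ when $\Sigma$ has order $3$.

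\end{document}
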